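# The multiplicities of the Yau–Zaslow formula in an arbitrary linear system

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper extends Beauville's form of the Yau–Zaslow formula to arbitrary linear systems on a K3 surface, and computes every multiplicity which occurs in it. Define integers $e(g)$ by
$$\sum_{g\ge0}e(g)z^g=\prod_{n\ge1}(1-z^n)^{-24}.$$
Let $S$ be a complex projective K3 surface, and $L$ a non-zero effective class with $L^2=2g-2\ge-2$. Following [Y-Z], Beauville [B] proved that, *if all the curves of $|L|$ are integral*, $e(g)$ counts the rational ones. The multiplicity of a curve is the Euler characteristic of its compactified Jacobian.

This multiplicity is positive ([F-G-S], see also [Z]), and it equals $1$ for the primitive class of a general surface [C]. For reduced curves it is determined by the links of the singularities [Ma, M-S-V], and refinements by point counts or motives are given in [K-T, P]. The total Gromov–Witten count is known in every class [K-M-P-S]. Much less is known about the contribution of an individual non-reduced curve (see the survey [D]). The cases I know of are multiple elliptic fibres [B-L], small multiples of nodal curves [W, L-W], and the nilpotent cones of Hitchin systems [S, Me]. We treat all curves here, and we obtain the whole Hodge–Deligne polynomial of the space which replaces the compactified Jacobian.

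For an effective divisor $D$ on $S$, this space is the moduli space $M_D$ of stable sheaves with support cycle $D$ and $\chi=-1$. Suppose that the components of $D$ are rational. Blow up points of $D$ until the total transform $\pi^*D=\sum n_iC_i$ has nodal support. Let $d_i$ be the degree of the normal bundle of the normalization of $C_i$, and let $s$ be the sum of the $n_i$ over the exceptional curves.

For a box of a partition $\lambda$, denote by $i,j$ its row and column, and by $a,l$ its arm and leg. Put
$$w_\lambda=\prod_{\square\in\lambda}(q^a-t^{l+1})(q^{a+1}-t^l),\qquad \tau_\lambda=\prod_{\square\in\lambda}(-q^{j-1/2}t^{i-1}),$$
$$W_{\lambda\mu}=\tilde H_\mu\Big[1-(q-1)(t-1)\sum_{\square\in\lambda}q^{-j}t^{-i}\Big].$$
Here $\tilde H_\mu$ is the modified Macdonald polynomial, normalized so that $\tilde H_{(2)}=s_2+qs_{11}$, and the brackets denote plethystic substitution. Attach a partition $\lambda^i$ to each $C_i$ in all possible ways, and form
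$$\mathcal Z=\sum_{(\lambda^i)}\ \prod_i\frac{\tau_{\lambda^i}^{-d_i}\,x_i^{|\lambda^i|}}{w_{\lambda^i}}\ \prod_{\text{nodes}}W_{\lambda^i\lambda^j},$$
where at each node $C_i$ and $C_j$ are the components, possibly equal, which carry the two branches. We expand the coefficients of $\mathcal Z$ as Laurent series in $t$.

**Theorem.** a) *Let $P_D(q)$ be the coefficient of $t^{1-s}\prod x_i^{n_i}$ in $(q-1)\,q^{D^2/2}\log\mathcal Z$. Then $P_D\in\mathbf Z[q]$, and the Hodge–Deligne polynomial of $M_D$ is $P_D(uv)$.*

b) *For every $S$ and $L$ as above,*
$$e(g)=\sum_D P_D(1),$$
*where $D$ runs over the finitely many divisors of $|L|$ whose components are all rational.*

In particular the multiplicity of $D$ depends only on the weighted dual graph of a resolution. Over a finite field we also count the points of $M_D$ when the components have any genus (Theorem 5.4).

The proof has four steps:

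1) $e(g)=\sum e(M_D)$, and only the curves with rational components contribute (§1).

2) Over $\mathbf F_q$, the number of points of $M_D$ is a coefficient of the logarithm of a series counting sheaves without any stability condition (§2).

3) This logarithm transforms in a simple way under blowing up (§3).

4) For a nodal curve the series splits into contributions of the components and of the nodes (§4), and a node contributes $W_{\lambda\mu}$ (§5).

Step 1 is Beauville's argument, already applied to double curves in [W]. The truncation used in step 2 is adapted from [S, M-S]. The reduction by blowing up is Maulik's strategy for stable pairs [Ma], and the sheaves which appear in it are the perverse coherent sheaves of [N-Y]. Step 4 extends Mellit's factorization theorem [Me], and uses his interpretation of $\tilde H_\lambda$. Formulas of a similar shape were conjectured for wild Higgs bundles in [C-D-D-N-P]; see [H-J-O] for other counts of sheaves at a node.

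Two questions are not settled here. I do not prove that $P_D(1)\ge0$ for every non-reduced $D$, nor that the rational curves in the imprimitive classes of a very general K3 surface are nodal.

## 1. The moduli space of a linear system

(1.1) A *pure sheaf* on a smooth surface will mean a coherent sheaf of pure dimension one, or zero. We write $[F]$ for its support cycle. It has a two-term locally free resolution, whose determinant has divisor $[F]$; hence $F$ is an $\mathcal O_{[F]}$-module.

Let $\Gamma$ be an integral curve on the surface, with normalization $\nu:\tilde\Gamma\to\Gamma$. We view
$$\mathcal E_\Gamma(F)=\mathcal Hom(\nu_*\mathcal O_{\tilde\Gamma},F)$$
as a vector bundle on $\tilde\Gamma$. The functor $\mathcal E_\Gamma$ is left exact, and evaluation at $1$ embeds $\nu_*\mathcal E_\Gamma(F)$ into $F$. If $\Gamma$ has multiplicity $n>0$ in $[F]$, the rank of $\mathcal E_\Gamma(F)$ lies between $1$ and $n$.

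(1.2) A pure sheaf with $\chi=-1$ is semi-stable if and only if all its non-zero subsheaves have $\chi<0$, and it is then stable. This condition does not involve the polarization. Let $M$ be the moduli space of these sheaves on $S$ with $c_1=L$. By Yoshioka's theorem ([Y], see also [B-M], §6), $M$ is a projective manifold deformation equivalent to $S^{[g]}$. Therefore $e(M)=e(g)$ by [G]. The fibre of the support morphism $M\to|L|$ over $D$ is $M_D$. When $D$ is integral, this is its compactified Jacobian.

**Proposition 1.3.** *If $D$ has a non-rational component $\Gamma$, then $e(M_D)=0$.*

*Proof*: Let $p$ be a prime larger than the multiplicity of $\Gamma$. Topologically, $D$ is obtained from the normalizations of its components by identifying finitely many points. So $H^1(D,\mu_p)\to H^1(\tilde\Gamma,\mu_p)$ is onto, and there is a line bundle $N$ of order $p$ on the scheme $D$ such that $\nu^*N$ is non-trivial.

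Tensor product with $N$ preserves Euler characteristics, so it acts on $M_D$. If $F\otimes N\cong F$, then $\mathcal E_\Gamma(F)\otimes\nu^*N\cong\mathcal E_\Gamma(F)$. Taking determinants gives a contradiction, since the rank is prime to $p$. Thus $\mathbf Z/p$ acts freely on $M_D$, and every large prime divides $e(M_D)$. ∎

Since $S$ is not uniruled, it contains only finitely many rational curves of bounded degree. Integrating the Euler characteristic along the fibres of $M\to|L|$, we get:

**Corollary 1.4.** *We have $e(g)=\sum e(M_D)$, the sum being over the finite set of $D\in|L|$ with rational components.* ∎

## 2. Counting negative sheaves

(2.1) Until (5.5) we work over $k=\mathbf F_q$. Let $Y$ be a smooth projective surface, and $C\subset Y$ a reduced curve with geometrically integral components $C_i$. A *sheaf on $C$* will be a pure sheaf on $Y$ supported set-theoretically in $C$. We write $\mathcal E_i$ for $\mathcal E_{C_i}$.

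Call such a sheaf $F$ *negative* if no $\mathcal E_i(F)$ has a subsheaf with $\chi>0$. By left exactness, subsheaves and extensions of negative sheaves are negative. If no subsheaf of $F$ has $\chi>0$, then $F$ is negative.

With $x^{\sum n_iC_i}=\prod x_i^{n_i}$, put
$$\mathrm{wt}(F)=\frac{(-q^{1/2})^{-[F]^2}\,t^{-\chi(F)}\,x^{[F]}}{|\mathrm{Aut}\,F|},\qquad Z(Y,C)=\sum_{F\text{ negative}}\mathrm{wt}(F),$$
the sum being over isomorphism classes. We use $[x^D]$, $[t\,x^D]$, etc. to denote coefficients.

**Lemma 2.2.** *The coefficients $[x^D]Z(Y,C)$ are well-defined Laurent series in $t$.*

*Proof*: Fix a polarization. Choose $m$ so large that $\mathcal O_{D'}(m)$ is not negative for any divisor $0<D'\le D$. Let $F$ be negative with $[F]=D$. A non-zero section of $F(-m)$ would generate some $\mathcal O_{D'}$, so $H^0(F(-m))=0$. Hence $\chi(F'(-m))\le0$ for every $F'\subset F$. This bounds $\chi(F)$ from above, as well as the slopes of the subsheaves of $F$. For each value of $\chi$ the sheaves $F$ therefore form a bounded family, which has finitely many members over $k$. ∎

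(2.3) Let $A,B$ be sheaves on $C$ with $\mathrm{Ext}^2(B,A)=0$. Let $n_F$ be the number of subsheaves of $F$ which are isomorphic to $A$ and have quotient isomorphic to $B$. The number of classes in $\mathrm{Ext}^1(B,A)$ with middle term $F$ is
$$n_F\,\frac{|\mathrm{Hom}(B,A)|\,|\mathrm{Aut}\,A|\,|\mathrm{Aut}\,B|}{|\mathrm{Aut}\,F|}.$$
By Riemann–Roch, $\dim\mathrm{Ext}^1(B,A)-\dim\mathrm{Hom}(B,A)=[A]\cdot[B]$. So for any function $\varphi$ of the isomorphism class,
$$\sum_F n_F\,\mathrm{wt}(F)\,\varphi(F)=\mathrm{wt}(A)\,\mathrm{wt}(B)\cdot\big(\text{mean value of }\varphi\text{ on }\mathrm{Ext}^1(B,A)\big).$$

**Proposition 2.4.** *If $K_Y$ is trivial, then*
$$|M_D(k)|=(q-1)\,q^{D^2/2}\,[t\,x^D]\log Z(Y,C).$$

*Proof*: The Harder–Narasimhan filtration cuts a sheaf $F$ on $C$ uniquely into three pieces, whose slopes are respectively positive, zero and negative. The last two pieces are always negative sheaves, so $F$ is negative if and only if the first one is. The hypothesis of (2.3) holds by Serre duality. We get accordingly
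$$Z(Y,C)=Z_+Z_0Z_-.$$
The series $Z_+$ and $Z_0$ contain no positive power of $t$, so neither do their logarithms.

The series $Z_-$ counts the sheaves all of whose non-zero subsheaves have $\chi<0$. Those with $\chi=-1$ are the $k$-points of the spaces $M_D$, and their automorphism group is $k^*$. Since $D^2$ is even,
$$Z_-=1+t\sum_D\frac{q^{-D^2/2}\,|M_D(k)|}{q-1}\,x^D+O(t^2).\qquad∎$$

## 3. Blowing up a point

The canonical class of $Y$ is now arbitrary. Let $\pi:Y'\to Y$ be the blow-up of a point $p\in C(k)$, let $E$ be the exceptional curve, and put $C'=\pi^{-1}(C)_{\rm red}$. Serre duality gives
$$\mathrm{Ext}^j(\mathcal O_E,F)\cong\mathrm{Ext}^{2-j}(F,\mathcal O_E(-1))^*.$$

**Lemma 3.1.** *The functor $\pi^*$ is an equivalence from the sheaves on $C$ to the sheaves $F$ on $C'$ with $\mathrm{Ext}^*(\mathcal O_E,F)=0$. We have*
$$[\pi^*G]=\pi^*[G],\qquad\chi(\pi^*G)=\chi(G),\qquad\mathcal E_i(\pi^*G)=\mathcal E_i(G)(-E).$$

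*Proof*: Pulling back a two-term resolution shows that $L\pi^*G=\pi^*G$ is pure, with cycle $\pi^*[G]$. By [O], $L\pi^*$ is fully faithful with left inverse $R\pi_*$, and its image is defined by the vanishing of $\mathrm{Ext}^*(-,\mathcal O_E(-1))$.

Let $F$ be a sheaf on $C'$ in this image. From $F=L\pi^*R\pi_*F$ we get $\pi^*R^1\pi_*F=0$, hence $R^1\pi_*F=0$. The sheaf $\pi_*F$ is pure, because $\mathrm{Hom}(k_p,\pi_*F)=\mathrm{Hom}(\mathcal O_E,F)=0$. This proves the equivalence. The last formula is Grothendieck duality, since $\pi^!G=\pi^*G(E)$. ∎

Let $\mathcal B$ be the class of negative sheaves supported on $E$. Let $\mathcal A$ be the class of sheaves $A$ on $C'$ with
$$\mathrm{Hom}(\mathcal O_E,A)=\mathrm{Hom}(A,\mathcal O_E(-1))=0.$$
The first of these conditions is exactly negativity along $E$.

**Lemma 3.2.** a) *If $A\in\mathcal A$, $B\in\mathcal B$, and $N$ is a line bundle with $N\cdot E\le0$, then $\mathrm{Hom}(A,B\otimes N)=0$.*

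b) *Every negative sheaf $F$ on $C'$ has a unique subsheaf $A\in\mathcal A$ with $F/A\in\mathcal B$.*

c) *The groupoid $\mathcal A$ is equivalent to that of pairs $(G,Q)$, where $G$ is a sheaf on $C$ and $Q$ is a quotient of the vector space $G\otimes k_p$. The equivalence is given by*
$$0\to A\to\pi^*G\to Q\otimes\mathcal O_E\to0 .$$
*Moreover $\dim Q=[A]\cdot E$, and $A$ is negative if and only if $\pi^*G$ is.*

*Proof*: a) Filter $B$ by the kernels $B_j$ of $B\to B(jE)$. Then $B_1=\mathcal E_E(B)$, and $B_j/B_{j-1}$ embeds into $B_1((j-1)E)$. Since $E^2=-1$, the sheaves $B$ and $B\otimes N$ are successive extensions of subsheaves of $\mathcal O_E(-1)$.

b) Among the subsheaves $A$ with $F/A\in\mathcal B$, take one whose cycle is minimal. The kernel of a non-zero map $A\to\mathcal O_E(-1)$ would contradict minimality, so $A\in\mathcal A$. Uniqueness follows from a).

c) For $A\in\mathcal A$, the only non-zero group $\mathrm{Ext}^j(\mathcal O_E,A)$ is $Q=\mathrm{Ext}^1(\mathcal O_E,A)$, so its dimension is $[A]\cdot E$. Since $\mathrm{Ext}^*(\mathcal O_E,\mathcal O_E)=k$, the universal extension $F$ of $Q\otimes\mathcal O_E$ by $A$ satisfies $\mathrm{Ext}^*(\mathcal O_E,F)=0$. By Lemma 3.1 we have $F=\pi^*G$.

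Conversely, the kernel $A$ attached to a pair $(G,Q)$ satisfies $R\mathrm{Hom}(\mathcal O_E,A)=Q[-1]$. So it lies in $\mathcal A$, and $\pi^*G$ is its universal extension. Finally, $A$ and $\pi^*G$ have the same bundles $\mathcal E_i$ on the components other than $E$, and both are negative along $E$. ∎

**Proposition 3.3.** *Let $D>0$ be a divisor supported on $C$, of multiplicity $m$ at $p$. Then*
$$[x^{\pi^*D}]\log Z(Y',C')=t^{-m}\,[x^D]\log Z(Y,C).$$

*Proof*: Lemma 3.2 a) with $N=K_{Y'}$ gives $\mathrm{Ext}^2(B,A)=0$. By b) and (2.3) we have $Z(Y',C')=Z_{\mathcal A}Z_{\mathcal B}$, where the factors count the negative sheaves of $\mathcal A$ and of $\mathcal B$. The series $\log Z_{\mathcal B}$ involves only the variable attached to $E$, so it does not contribute.

Grade the monomials by the intersection number with $E$. By c), $Z_{\mathcal A}$ has only terms of degree $\ge0$. So the degree $0$ part of its logarithm is the logarithm of its degree $0$ part. The latter is the sum of $\mathrm{wt}(\pi^*G)$ over the sheaves $G$ such that $\pi^*G$ is negative.

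Choose a line bundle $N$ on the formal neighbourhood of $C$, of degree $\mathrm{mult}_pC_i$ on each $C_i$. To obtain one, take divisors of these degrees on the smooth part of $C$ and lift their local equations. By Lemma 3.1, $\pi^*G$ is negative if and only if $G\otimes N^{-1}$ is. Since $\chi(G)=\chi(G\otimes N^{-1})+\mathrm{mult}_p[G]$, the formula follows. ∎

## 4. Curves with normal crossings

(4.1) Let $(R_i,\mathfrak m_i)$ be the local ring of $Y$ at the generic point of $C_i$, and let $V_i$ be the stalk of $F$ at that point. The *type* of $F$ along $C_i$ is the partition whose $j$-th part is the dimension of $\mathfrak m_i^{j-1}V_i/\mathfrak m_i^jV_i$.

For a smooth projective curve $\Gamma$, a sheaf on $\Gamma\times0\subset\Gamma\times\mathbf P^1$ is a vector bundle $\mathcal V$ on $\Gamma$ with a nilpotent endomorphism $\theta$. Since $\mathcal V$ is a successive extension of subsheaves of $\ker\theta$, this sheaf is negative if and only if $\mathcal V$ has no subsheaf with $\chi>0$. Put
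$$\Omega_\lambda(\Gamma)=\sum\frac{t^{-\chi(\mathcal V)}}{|\mathrm{Aut}(\mathcal V,\theta)|},$$
the sum being over the negative pairs of type $\lambda$. Up to duality and a twist, this is the series which Schiffmann [S] computed in terms of the zeta function of $\Gamma$.

(4.2) Let $X=(X_1,X_2,\dots)$ be variables. To a $k[[v]]$-module $J$ of finite length we attach the symmetric function
$$\Phi(J)=\sum_{0=J_0\subset J_1\subset\cdots}\ \prod_jX_j^{\dim J_j/J_{j-1}},$$
where the sum is over the increasing exhaustive sequences of submodules. We shall use the following theorem of Mellit ([Me], §5; his bundles are our $\mathcal V(1)$):

*For $\Gamma=\mathbf P^1$ and $o\in\Gamma(k)$, the sum over the negative pairs of type $\lambda$ is*
$$\sum\frac{t^{-\chi(\mathcal V)}\,\Phi(\mathcal V_o,\theta_o)}{|\mathrm{Aut}(\mathcal V,\theta)|}=\frac{\tilde H_\lambda[X]}{w_\lambda}.$$
*In particular $\Omega_\lambda(\mathbf P^1)=1/w_\lambda$.*

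Assume now that the singularities of $C$ are nodes, whose branches are defined over $k$. Let $N_i$ be the normal bundle of the immersion $\tilde C_i\to Y$, and $d_i$ its degree.

**Proposition 4.3.** *There are Laurent series $W'_{\lambda\mu}$ in $t$, depending only on $q,\lambda,\mu$, with $W'_{\lambda\mu}=W'_{\mu\lambda}$ and $W'_{\emptyset\mu}=1$, such that:*

a) *The sum of the weights of the negative sheaves on $C$ of types $(\lambda^i)$ is*
$$\prod_i\Omega_{\lambda^i}(\tilde C_i)\,\tau_{\lambda^i}^{-d_i}x_i^{|\lambda^i|}\ \prod_{\rm nodes}W'_{\lambda^i\lambda^j}.$$

b) *Let $\ell$ be a smooth curve with $\ell\cdot C=1$, not contained in $C$, which meets a component $C_i\cong\mathbf P^1$. If each weight is multiplied by $\Phi(F|_\ell)$, the sum is multiplied by $\tilde H_{\lambda^i}[X]$.*

*Proof*: We describe the sheaves by lattices, and compare $C\subset Y$ with the disjoint union of the curves $\tilde C_i\times0\subset\tilde C_i\times\mathbf P^1$.

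(4.3.1) *Lattices.* Consider one component and omit the index $i$. Let $(h_1,\dots,h_r)$ be the conjugate of $\lambda$. Put $K=R/\mathfrak m$ and
$$V=\bigoplus_{j=1}^r\mathfrak m^{1-h_j}/\mathfrak m .$$
The socle of $V$ is $K^r$, and the subspaces $K^r\cap\mathfrak m^jV$ form a coordinate flag in it. The group $\mathsf G=\mathrm{Aut}_R(V)$ maps onto the stabilizer $\mathsf P(K)\subset GL_r(K)$ of this flag. The kernel is $U=1+I$, where $I$ is the nilpotent ideal of endomorphisms vanishing on the socle.

A closed point $b$ of the normalization, lying over $p\in C$, defines a branch of $C$ with equation $f_b\in\hat{\mathcal O}_{Y,p}$. Extending scalars to the localization of $\hat{\mathcal O}_{Y,p}$ at $(f_b)$, we get $V_b$, $\mathsf G_b$ and $U_b$. The module $V_b$ contains the lattice
$$\Lambda_b^0=\bigoplus_jf_b^{1-h_j}\hat{\mathcal O}_{Y,p}\big/f_b\hat{\mathcal O}_{Y,p}.$$
Let $\mathsf G_{\mathbf A}$ and $U_{\mathbf A}$ be the restricted products with respect to the stabilizers of these lattices. We normalize the Haar measure on $U_b$ so that the stabilizer of $\Lambda^0_b$ has volume $1$.

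From now on we take products over all the components. We write $V_p,\Lambda_p^0,U_p$ for the products over the branches through $p$.

A sheaf on $C$ with generic stalks $V_i$ amounts to a family of $\hat{\mathcal O}_{Y,p}$-lattices $\Lambda_p\subset V_p$, with $\Lambda_p=\Lambda_p^0$ for almost all $p$. Isomorphisms are given by the elements of $\mathsf G$. If $F^0$ corresponds to $(\Lambda_p^0)$, then
$$\chi(F)=\chi(F^0)+\sum_p[\Lambda_p:\Lambda_p^0],$$
where the brackets denote relative dimension over $k$. The number $\deg\gamma=[\gamma\Lambda:\Lambda]$ does not depend on $\Lambda$. It defines a homomorphism, which vanishes on the torsion groups $U_b$.

The bundles $\mathcal E_i(F)$ form together a bundle $\mathcal E(F)$ on the normalization of $C$. Its completion at $b$ is the intersection of $\Lambda_p$ with the socle of $V_b$. In particular $\mathcal E(F^0)$ is the trivial bundle.

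(4.3.2) *The product formula.* To sum $t^{-\chi(F)}/|\mathrm{Aut}\,F|$, we may first fix $\mathcal E=\mathcal E(F)$ and count the sheaves $F$ modulo $U$, and then count the bundles $\mathcal E$ modulo $\mathsf P(K)$. In both counts an orbit is weighted by the inverse of the order of its stabilizer. Negativity is a condition on $\mathcal E$ alone.

The group $\mathsf P(K_b)$ acts transitively on the lattices of the socle of $V_b$. So we can write $\mathcal E=\gamma\,\mathcal E(F^0)$ with $\gamma\in\mathsf G_{\mathbf A}$. The sheaves to be counted are then the families $\gamma\cdot(\Lambda_p)$ with $\Lambda_p\in\mathcal L_p$, where $\mathcal L_p$ is the set of lattices which meet the socle of each $V_b$ in the same way as $\Lambda_p^0$.

The $U$-orbits contained in the $U_{\mathbf A}$-orbit of $F$ have total weight $\mathrm{vol}(U\backslash U_{\mathbf A})/\mathrm{vol}(\mathrm{Stab}\,F)$. Let $\rho(\gamma)$ be the factor by which conjugation by $\gamma$ multiplies the measure of $U_{\mathbf A}$. We obtain
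$$\sum_F\frac{t^{-\chi(F)}}{|\mathrm{Aut}\,F|}=t^{-\chi(F^0)}\,\mathrm{vol}(U\backslash U_{\mathbf A})\cdot\sum_{\mathcal E}\frac{t^{-\deg\gamma}}{\rho(\gamma)\,|\mathrm{Stab}\,\mathcal E|}\cdot\prod_pc_p,\tag{$*$}$$
where
$$c_p=\sum_{\Lambda\in\mathcal L_p/U_p}\frac{t^{-[\Lambda:\Lambda^0_p]}}{\mathrm{vol}(\mathrm{Stab}\,\Lambda)} .$$
The infinite product stands for the sum over the families of orbits which are almost all equal to the orbit of $\Lambda^0_p$. All terms are positive, and the left-hand side is a Laurent series by Lemma 2.2. So the rearrangement is valid, and each factor is a non-zero Laurent series.

(4.3.3) *Local comparison.* For each $b$ choose an isomorphism $\hat{\mathcal O}_{Y,p}\cong\hat{\mathcal O}_{\tilde C,b}[[f_b]]$ which is the identity modulo $f_b$. It identifies $V_b,\Lambda_b^0,\mathsf G_b,U_b$ with the corresponding objects for the surfaces $\tilde C_i\times\mathbf P^1$, and it induces the identity on the socles. Hence the sum over $\mathcal E$ in $(*)$ is the same in the two situations, and so are the factors $c_p$ at the smooth points of $C$.

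At a node $p$, with types $\lambda,\mu$ on its branches $b,b'$, the factor $c_p$ replaces the product $c_bc_{b'}$ of the factors of two smooth points. Put
$$W'_{\lambda\mu}=q^{-|\lambda||\mu|}\,\frac{c_p}{c_b\,c_{b'}}.$$
All our nodes are formally isomorphic to $uv=0$ in $\mathrm{Spec}\,k[[u,v]]$. So this series depends only on $q,\lambda,\mu$. It is symmetric, and it equals $1$ if $\lambda$ is empty.

(4.3.4) *The global constants.* It remains to compare $\chi(F^0)$ and $\mathrm{vol}(U\backslash U_{\mathbf A})$. We again treat one component. The sheaf $F^0$ has a filtration with quotients $N^{c}$, for $0\le c<h_j$. So $\chi(F^0)$ exceeds its value on the product surface by $d\sum_j\binom{h_j}2$.

Let $\mathcal I$ be the sheaf of elements of $I$ which preserve the lattices $\Lambda_b^0$. Filter $I$ by ideals $I_n$ with $II_n+I_nI+\mathfrak mI_n\subset I_{n+1}$. The groups $(1+I_n)/(1+I_{n+1})$ are then $K$-vector spaces, in which $\mathcal I$ induces vector bundles. For a vector bundle, the adelic quotient has volume $q^{-\chi}$ by Riemann–Roch. Multiplying these volumes gives
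$$\mathrm{vol}(U\backslash U_{\mathbf A})=q^{-\chi(\mathcal I)}.$$

A map from the $j$-th summand of $\Lambda_b^0$ to the $j'$-th, vanishing on the socle, is determined by the image of $f_b^{1-h_j}$. This image may be any element killed by $f_b^{h_j-1}$. So $\mathcal I$ has a filtration with quotients $N^{c+1-h_j}$, for all $j,j'$ and $0\le c<\min(h_j-1,h_{j'})$. Grouping $(j,j')$ with $(j',j)$, we find that the sum of these exponents is
$$-\frac12\sum_{j,j'}\big(h_jh_{j'}-\min(h_j,h_{j'})\big)=-\frac12\Big(|\lambda|^2-\sum_n\lambda_n^2\Big).$$

Finally,
$$[F]^2=\sum_id_i|\lambda^i|^2+2\sum_{\rm nodes}|\lambda^i||\lambda^j|.$$
The second sum has been included in $W'$. Thus the contribution of a component differs from that on the product surface by the factor
$$\Big((-1)^{|\lambda|}\,q^{\frac12\sum\lambda_n^2}\,t^{\sum\binom{h_j}2}\Big)^{-d}=\tau_\lambda^{-d}.$$
This proves a).

(4.3.5) The function $\Phi(F|_\ell)$ depends only on the isomorphism class of the lattice at $p=\ell\cap C$. So inserting it changes only the factor $c_p$. In (4.3.3) we can choose the isomorphism at $p$ so that $\ell$ corresponds to the fibre $\{p\}\times\mathbf P^1$. Then b) follows from the same comparison and from (4.2). ∎

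## 5. The contribution of a node

We shall determine $W'_{\lambda\mu}$ by applying §3 to a smooth point. This requires two known facts on symmetric functions.

(5.1) If $J$ has Jordan type $\kappa$, then $\Phi(J)=q^{n(\kappa)}Q_\kappa[X/(1-q^{-1});q^{-1}]$, where $Q_\kappa$ is the Hall–Littlewood function. The description of the Hall algebra in [Mac], III.3, then says that *the mean value of $\Phi$ on $\mathrm{Ext}^1(J_1,J_2)$ is $\Phi(J_1)\Phi(J_2)$.*

For an extra variable $u$, the definition of $\Phi$ gives $\Phi(J)[X+u]=\sum_{J'\subset J}u^{\dim J/J'}\Phi(J')$. By Möbius inversion in the lattice of submodules,
$$\Phi(J)[X-u]=\sum_{a\ge0}(-u)^aq^{\binom a2}\sum_{J/J'\cong k^a}\Phi(J'),\tag{5.1 a}$$
where $v$ acts on $k^a$ by zero.

(5.2) Put $w=(q-1)(1-t)$ and $\mathrm{Exp}[A]=\exp\sum_np_n[A]/n$. Let $B_\lambda$ and $T_\lambda$ be the sum and the product of the monomials $q^{j-1}t^{i-1}$ over the boxes of $\lambda$. The identity of Garsia, Haiman and Tesler [G-H-T], expanded by the Cauchy formula, reads
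$$\mathrm{Exp}[X/w]\ \tilde H_\lambda[X+1]=\sum_\mu\frac{(-1)^{|\mu|}\,\tilde H_\mu[-1-wB_\lambda]}{T_\mu\,w_\mu}\,\tilde H_\mu[X].$$
Inverting $q$ and $t$ changes $\tilde H_\mu[X]$ into $(-1)^{|\mu|}T_\mu^{-1}\tilde H_\mu[-X]$, and $w_\mu$ into $(qt)^{-|\mu|}T_\mu^{-2}w_\mu$. If we do this and then replace $X$ by $-X/(q^{1/2}t)$, we get
$$t^{-|\lambda|}\,\mathrm{Exp}[-q^{1/2}X/w]\ \tilde H_\lambda[X-q^{1/2}t]=\tau_\lambda\sum_\mu\frac{\tau_\mu W_{\lambda\mu}}{w_\mu}\,\tilde H_\mu[X].\tag{5.2 a}$$

**Proposition 5.3.** *We have $W'_{\lambda\mu}=W_{\lambda\mu}$.*

*Proof*: Take $Y=\mathbf P^1\times\mathbf P^1$, $C=\mathbf P^1\times0$ and $\ell=0\times\mathbf P^1$, and blow up $p=C\cap\ell$. Then $C'$ consists of two $(-1)$-curves meeting at one node. The strict transform $\ell'$ of $\ell$ meets only $E$.

Let $\Sigma_\lambda$ be the sum of $\mathrm{wt}(F)\Phi(F|_{\ell'})$ over the negative sheaves on $C'$ of type $\lambda$ along the strict transform of $C$. We set the variables $x_i$ equal to $1$; the multiplicity of $E$ is still recorded by the degree in $X$. By Proposition 4.3,
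$$\Sigma_\lambda=\frac{\tau_\lambda}{w_\lambda}\sum_\mu\frac{\tau_\mu W'_{\lambda\mu}}{w_\mu}\,\tilde H_\mu[X].\tag{5.3 a}$$
Since $W'_{\emptyset\mu}=W_{\emptyset\mu}=1$, formula (5.2 a) gives $\Sigma_\emptyset=\mathrm{Exp}[-q^{1/2}X/w]$.

We now compute $\Sigma_\lambda$ by Lemma 3.2. Let $A\in\mathcal A$ and $B\in\mathcal B$. Since $(K_{Y'}+\ell')\cdot E=0$, the space $\mathrm{Ext}^2(B,A(-\ell'))$ vanishes. So the restriction map
$$\mathrm{Ext}^1(B,A)\to\mathrm{Ext}^1_{\ell'}(B|_{\ell'},A|_{\ell'})$$
is onto. By (2.3) and (5.1), $\Sigma_\lambda/\Sigma_\emptyset$ is therefore the sum of $\mathrm{wt}(A)\Phi(A|_{\ell'})$ over the negative $A\in\mathcal A$ of type $\lambda$.

Let $A$ correspond to $(G,Q)$, and put $a=\dim Q$. Then
$$\chi(A)=\chi(G)-a,\qquad[A]^2=[G]^2-a^2,\qquad A|_{\ell'}=\ker(G|_\ell\to Q).$$
We have $(-q^{1/2})^{a^2}t^a=(-q^{1/2}t)^aq^{\binom a2}$. So by (5.1 a), the sum over all $Q$, for fixed $G$, is
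$$\mathrm{wt}(G)\,\Phi(G|_\ell)[X-q^{1/2}t].$$
By Lemmas 3.1 and 3.2, $A$ is negative if and only if $G(-\ell)$ is, and $\chi(G)=\chi(G(-\ell))+|\lambda|$. Applying (4.2), we find
$$\Sigma_\lambda=\mathrm{Exp}[-q^{1/2}X/w]\cdot\frac{t^{-|\lambda|}\,\tilde H_\lambda[X-q^{1/2}t]}{w_\lambda}.$$
Compare this with (5.3 a) and (5.2 a). Since the $\tilde H_\mu$ are linearly independent, $W'_{\lambda\mu}=W_{\lambda\mu}$. ∎

Combining Propositions 2.4, 3.3, 4.3 and 5.3, we obtain:

**Theorem 5.4.** *Let $D>0$ be a divisor with geometrically integral components on a smooth projective surface over $\mathbf F_q$ with trivial canonical bundle. Suppose that a sequence of blow-ups of rational points of $D$ and of its total transforms turns it into $\pi^*D=\sum n_iC_i$, whose support has only nodes with branches defined over $\mathbf F_q$. Let $s$ be the sum of the $n_i$ over the exceptional curves. Then $|M_D(\mathbf F_q)|$ is the coefficient of $t^{1-s}\prod x_i^{n_i}$ in*
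$$(q-1)\,q^{D^2/2}\,\log\sum_{(\lambda^i)}\ \prod_i\Omega_{\lambda^i}(\tilde C_i)\,\tau_{\lambda^i}^{-d_i}x_i^{|\lambda^i|}\prod_{\rm nodes}W_{\lambda^i\lambda^j}.\qquad∎$$

(5.5) *Proof of the Theorem of the Introduction.* Let $D$ be a divisor with rational components on the complex K3 surface $S$. We have $\sum d_in_i\equiv D^2\equiv0 \pmod 2$. So $P_D$ is a rational function of $q$, with poles at most at $0$ and at roots of unity.

The surface $S$, the components of $D$, the centres of the blow-ups, the branches of the nodes and the isomorphisms $\tilde C_i\cong\mathbf P^1$ are all defined over a finitely generated subring $R_0$ of $\mathbf C$. So is the moduli space $M_D$ [L]. After localizing $R_0$, every specialization $R_0\to\mathbf F_q$ satisfies the hypotheses of Theorem 5.4, with the same weighted graph. Since $\Omega_\lambda(\mathbf P^1)=1/w_\lambda$, we get
$$|M_D(\mathbf F_q)|=P_D(q).$$

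A rational function which takes integer values at infinitely many integers is a polynomial. Thus $M_D$ has polynomial count, and by Katz's theorem [K] its Hodge–Deligne polynomial is $P_D(uv)$. In particular $P_D\in\mathbf Z[q]$ and $e(M_D)=P_D(1)$. This proves a), and b) follows by Corollary 1.4. ∎

## 6. Examples

On a K3 surface, a rational curve with nodes has $d=-2$. We shall use the formulas
$$w_{(1)}=w,\qquad W_{\lambda(1)}=W_{(1)\lambda}=1+\frac w{qt}\,B_\lambda(q^{-1},t^{-1}).$$

(6.1) *Reduced nodal curves.* Let $D$ be reduced and nodal, with $n$ rational components and $D^2=2g-2$. The coefficient of $x_1\cdots x_n$ in $\log\mathcal Z$ is
$$(q/w)^n\sum(w/qt)^{\text{number of edges}},$$
the sum being over the connected spanning subgraphs of the dual graph. Only the trees produce positive powers of $t$. Hence $P_D=\kappa\,q^g$, where $\kappa$ is the number of spanning trees. For $n=1$ we recover Beauville's multiplicity $1$.

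(6.2) *A triple point.* Let $D$ be a Kodaira fibre of type IV. One blow-up gives $\pi^*D=C_1+C_2+C_3+3E$, with $s=3$. The corresponding coefficient of $\log\mathcal Z$ is $t^{-5}(2q+1+q/t)/w$. So $P_D=3q+1$, as expected from $M_D\cong D$.

(6.3) *Double curves.* Let $D=2C+C_1+\dots+C_r$, where $C$ is a rational curve with $\delta$ nodes, and the $C_i$ are disjoint smooth rational curves with $C\cdot C_i=1$. Put
$$\omega(q,t)=W_{(2)(2)}=q^{-4}\big(1+(q+1)(q^2-1)t^{-1}+(q^2-1)(q^2-q)t^{-2}\big).$$
The coefficient of $x^D$ in $\log\mathcal Z$ is
$$q^2t^{-r}\left(\frac{q^2(1+q^{-1})^r\,\omega(q,t)^\delta}{w_{(2)}}+\frac{t^2(1+t^{-1})^r\,\omega(t,q)^\delta}{w_{(1,1)}}-\frac{2^{r-1}(1+w/qt)^{2\delta}}{w^2}\right).$$
This function of $t$ vanishes at infinity. Its only non-zero poles are at most simple poles at $t=1$ and, if $r=0$, at $t=-1$. Partial fractions give $P_{2C}=\delta\,q^{4\delta-3}$, and for $r\ge1$
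$$P_D=q^{4\delta}\left(\frac{(q+1)^{r-1}+(2q)^{r-2}\big((r-3)(q-1)-2\big)}{(q-1)^2}+2^r\delta\,q^{r-3}\right).$$
Thus $2C$ has multiplicity $\delta$, as found in [W]. For $r\ge1$ the curve $D$ has multiplicity
$$2^{r-4}(r-1)(r-2)+2^r\delta .$$

For $\delta=0$ and $r=4$ we get $P_D=5q+1$, the class of a fibre of type $I_0^*$. For $\delta=r=1$ we get the multiplicity $2$, which is the contribution of a section and a double nodal fibre in [B-L].
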